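\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator*{\E}{{\bf E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Time Lower Bounds for Fast Sketching\\ and the Fourier Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\maketitle
\begin{abstract}
Fast regression with an $\ell_\infty$ guarantee, fast Johnson--Lindenstrauss embeddings and fast restricted isometries are built on Fourier-type transforms, and spend a logarithmic number of operations on each input coordinate. We ask whether this cost is necessary. Our model is the linear circuit, with no restriction on depth or memory.

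Our main result is that the logarithm is necessary for stable circuits, in which almost every rounding error is amplified by at most a constant factor. The coefficients may be arbitrary. A stable circuit for a restricted isometry of order $k$ with $n$ columns and at most $n/2$ rows has size
\[
s\gtrsim n\log k .
\]
We deduce tight bounds for Johnson--Lindenstrauss embeddings and for sketch-and-solve regression with the $\ell_\infty$ guarantee. The subsampled randomized Hadamard transform attains them. We also show that no circuit for the Fourier transform is both asymptotically smaller than the FFT and as accurate.

We then replace stability by the classical assumption of bounded coefficients. In this model the \emph{normalized} Fourier transform needs $\Omega(n\log\log n)$ gates, even to constant accuracy, and so does any optimal Johnson--Lindenstrauss map that halves the dimension. Earlier superlinear bounds in this model need large singular values, and these matrices have none. Finally, we show that some restriction is unavoidable: for every $k$, there is a restricted isometry of order $k$ with an unstable circuit of only $3n$ gates.
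\end{abstract}
\thispagestyle{empty}
\end{titlepage}

\section{Introduction}

A sketch is a random matrix $S\in\R^{m\times n}$, with $m$ smaller than $n$, that is applied to the data before a problem is solved. In least squares regression \cite{sar06} one is given $A\in\R^{n\times d}$ and $b\in\R^n$, and returns $x'=(SA)^\dagger Sb$ in place of $x^*=A^\dagger b$. Price, Song and Woodruff \cite{psw17} showed that a good sketch spreads the error evenly over the coordinates:
\begin{equation}\label{eq:linf}
\norm{x'-x^*}_\infty\le\frac{\eps}{\sqrt d}\,\norm{Ax^*-b}_2\,\norm{A^\dagger}_2 .
\end{equation}
Song, Ye, Yin and Zhang \cite{syyz23} studied this guarantee further. Two other standard requirements on a sketch are the Johnson--Lindenstrauss (JL) property and the restricted isometry property (RIP). The first asks that $S$ preserve the norm of each fixed vector with high probability. The second asks that it preserve the norms of all $k$-sparse vectors.

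The number of rows needed for these guarantees is well understood. Much less is known about the time needed to apply $S$ to a vector. The standard choices behave as follows.
\begin{itemize}
\item A Gaussian matrix has all three properties, and costs $O(nm)$ operations.
\item A Count-Sketch matrix with $O(1)$ nonzeros per column \cite{cw13} costs $O(n)$ operations. However, it can violate \eqref{eq:linf} with constant probability \cite{psw17}, and sparse matrices are also limited as JL and RIP matrices \cite{nn13}.
\item The subsampled randomized Hadamard transform (SRHT) has all three properties with slightly more rows than a Gaussian matrix \cite{psw17,rv08,kw11}. It costs $O(n\log m)$ operations \cite{al09}.
\end{itemize}
Fast transforms from \cite{ac09} to \cite{jpsss22} pay a logarithm of this kind. Lower bounds on sparsity do not explain it, because the SRHT is dense and yet fast. The question is whether some other algorithm can give these guarantees at the speed of Count-Sketch.

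\subsection{Our Contributions}

We model an algorithm for $x\mapsto Sx$ as a \emph{linear circuit}: each gate computes a linear combination of two earlier values, and the size $s$ is the number of gates. The circuit may be chosen after $S$ is sampled. No superlinear lower bound is known for unrestricted linear circuits computing any explicit matrix \cite{val77}, and we do not prove one. We prove lower bounds under either of two restrictions.

The first restriction is numerical stability. If the value on a wire $e$ suffers a relative error $\xi$, the computed matrix changes by $\kappa_e|\xi|$ in spectral norm, for a number $\kappa_e$ that we call the \emph{sensitivity} of the wire. A circuit is \emph{$K$-stable} if all but $n/4$ of its wires have sensitivity at most $K$. The usual circuits for the FFT, the SRHT and Count-Sketch are $O(1)$-stable.

\begin{theorem}[Main Theorem, informal]\label{thm:main}
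Let $S$ have at most $n/8$ rows, and suppose that an $O(1)$-stable circuit of size $s$, with arbitrary coefficients, computes $S$.
\begin{enumerate}
\item[(a)] If $S$ has the RIP of order $k$, then $s\gtrsim n\log k$.
\item[(b)] If $S$ is a JL embedding with distortion $\eps$ and failure probability $\delta\le(9n)^{-4}$, then $s\gtrsim n\log(m_0/\log n)$, where $m_0=\eps^{-2}\log(1/\delta)$ is the optimal dimension.
\item[(c)] If $S$ is a subspace embedding that satisfies \eqref{eq:linf} with probability $0.99$, and $n\le d^{1.99}/\eps^2$, then $s\gtrsim n\log d$.
\end{enumerate}
\end{theorem}

The formal statements are Theorem~\ref{thm:stable}, Corollary~\ref{cor:jl} and Theorem~\ref{thm:linf}. The SRHT matches (a) for $k\ge\log n$, (b) for $m_0\ge\log^2n$, and (c) for $\eps\ge1/\mathrm{poly}(d)$, whenever it reduces the dimension. Part (c) extends the Count-Sketch counterexample of \cite{psw17} to every oblivious sketch with a stable circuit of size $o(n\log d)$.

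The method also trades time against accuracy. Give every wire an independent relative error of mean zero and variance $\eta^2$. To first order, the mean square error on a random unit input is $\eta^2\sum_e\kappa_e^2/n$. We call $\rho^2=1+\sum_e\kappa_e^2/n$ the \emph{noise gain}; the term $1$ accounts for rounding the input. The FFT has $s=n\log_2n$ and $\rho^2=1+\log_2n$.

\begin{theorem}[The FFT is optimal for its accuracy; informal version of Corollary~\ref{cor:fft}]\label{thm:fftinf}
Every linear circuit for the normalized Fourier or Hadamard transform has $s\rho^2\gtrsim n\log^2n$.
\end{theorem}

The second restriction is the classical one, that all coefficients are bounded by a constant \cite{mor73}. Such a circuit can be very unstable. Even so, it cannot have linear size.

\begin{theorem}[Bounded coefficients; informal version of Corollary~\ref{cor:bounded}]\label{thm:bddinf}
A circuit with bounded coefficients needs $\Omega(n\log\log n)$ gates to compute the normalized Fourier or Hadamard transform, even up to error $1/100$ in spectral norm. It needs $\Omega(m_0\log\log m_0)$ gates to compute a JL embedding with at most $n/2$ rows, if $\delta\le(9n)^{-4}$ and $\log^2n\le m_0\le n$.
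\end{theorem}

To our knowledge, this is the first superlinear lower bound for an explicit unitary matrix in this model. It also rules out linear-size circuits with bounded coefficients for JL embeddings with $m_0=\Theta(n)$.

One might expect Theorem~\ref{thm:main} to be true for all circuits, with stability needed only by the proof. That is false.

\begin{theorem}[Stability cannot be dropped; informal version of Theorem~\ref{thm:example}]\label{thm:exinf}
For every $k$ and $\eps$, and suitable large $n$, circuits with $3n$ gates compute an RIP matrix of order $k$, and a JL embedding with distortion $\eps$ and failure probability $(9n)^{-4}$.
\end{theorem}

Here $n$ is enormous compared with $k$ and $1/\eps$. It remains open whether unstable circuits help when $k=n^{\Omega(1)}$, and whether $\log\log n$ can be improved in Theorem~\ref{thm:bddinf}.

\subsubsection{Comparison to Earlier Lower Bounds}

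Morgenstern \cite{mor73} proved that the \emph{unnormalized} Fourier transform needs $\Omega(n\log n)$ gates with bounded coefficients, because its determinant has modulus $n^{n/2}$. That argument and its refinements \cite{cha98,raz03} detect only large singular values. They give the same bound for $\sqrt n\,I$, and nothing for a unitary matrix.

The closest work on sketching is by Fandina, H{\o}gsgaard and Larsen \cite{fhl23}. They apply the determinant method to JL embeddings and obtain bounds of up to $\Omega(m\log m)$. The circuit is required to compute a large multiple of $S$, and the logarithm comes from that multiple. Our bounds concern $S$ itself, and those of Theorem~\ref{thm:main} grow with the input dimension $n$.

The closest work on the normalized Fourier transform is by Ailon. Using a matrix entropy, he proved a bound of $\Omega(n\log n)$ for $2\times2$ unitary gates \cite{ail13}. He extended it to $\Omega((n\log n)/K)$ for sequences of rotations and scalings whose intermediate maps have condition number at most $K$ \cite{ail16}, and showed that a speedup creates many ill-conditioned directions \cite{ail15}. These algorithms work in place or with limited extra space. A $K$-conditioned in-place algorithm is $K$-stable, so Corollary~\ref{cor:fft} extends the in-place bound to general circuits.

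\subsubsection{Proof Techniques}

\noindent{\bf Theorems \ref{thm:main} and \ref{thm:fftinf}.}
Run the circuit forward on one vector and backward on another, and multiply the two values on each wire. The products form a conserved flow. This is Tellegen's theorem for signal-flow graphs \cite{fet71}. We choose one such flow for each input $i$. The forward vector is the projection of $e_i$ onto the kernel of $S$, and the backward vector is the $i$th column of $S$. On average a constant amount of flow leaves input $i$. None reaches the outputs, and the RIP prevents much from returning to the $k$ nearest inputs. So it travels a distance $\Omega(\log k)$. By Cauchy--Schwarz, all these flows together load a wire by at most twice its sensitivity. We then compare total distance with total capacity, as for multicommodity flows \cite{lr99}.

\medskip\noindent{\bf Theorem \ref{thm:bddinf}.}
The flow argument survives the removal of a small constant fraction of the input and output dimensions. The determinant method shows that after such a removal, a circuit with $Cn$ bounded gates has all sensitivities at most $2^{O(C)}$. Hence $2^{O(C)}\gtrsim\log n$.

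\medskip\noindent{\bf Theorem \ref{thm:exinf}.}
We embed a graph of large degree in Euclidean space so that its edges are short and nearly orthogonal to one another. The normalized edges are the columns of $S$. Each input is then added to just two vertices, and the remaining work is done on the much smaller vertex set. The graph is the $\mathbb Z_2$-homology cover used by Arzhantseva, Guentner and \v{S}pakula \cite{ags12}.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$, and $f\gtrsim g$ if $f\ge cg$ for an absolute constant $c>0$. The field $\F$ is $\R$ or $\mathbb C$; for JL embeddings and regression it is $\R$. Unmarked norms are Euclidean or spectral. We write $S_T$ for the submatrix with columns in $T$.

\begin{definition}[Linear Circuit]
A linear circuit is a directed acyclic multigraph whose nodes are $n$ inputs and $s$ gates. An input has no incoming wire, and a gate has at most two. Each wire $e=(a,g)$ has a coefficient $t_e\in\F$. Nodes $o_1,\dots,o_m$ are designated as outputs. Define row vectors $v_a\in\F^n$ and column vectors $u_a\in\F^m$ by $v_i=e_i^\top$ for each input $i$, and
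\begin{equation}\label{eq:rec}
v_g=\sum_{e=(a,g)}t_ev_a\quad\text{for each gate }g,\qquad
u_a=\sum_{l:\,o_l=a}e_l+\sum_{e=(a,g)}t_eu_g\quad\text{for each node }a.
\end{equation}
The circuit computes the matrix $S$ with rows $v_{o_1},\dots,v_{o_m}$.
\end{definition}

On input $x$, node $a$ has value $v_ax$, and adding $1$ to that value adds $u_a$ to the output. In particular $u_i=Se_i$ for each input $i$. Replacing $t_e$ by $(1+\xi)t_e$ adds $\xi t_eu_gv_a$ to $S$.

\begin{definition}[Stability]
The sensitivity of the wire $e=(a,g)$ is $\kappa_e=|t_e|\norm{u_g}\norm{v_a}$. For $K\ge1$, a circuit is $K$-stable if at most $n/4$ wires have $\kappa_e>K$.
\end{definition}

This charges a relative error to each operand of each gate, as in floating-point arithmetic without a guard digit \cite[Chapter 2]{hig02}. Rescaling internal gates does not change the sensitivities.

\begin{definition}[RIP and JL]
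A matrix $S$ is $(k,\eta)$-RIP if $\norm{S_T^*S_T-I}\le\eta$ whenever $|T|\le k$. A random matrix $S$ is $(\eps,\delta)$-JL if $\Pr[\,|\norm{Sx}^2-1|>\eps\,]\le\delta$ for every unit vector $x$.
\end{definition}

\section{Warmup: The Fourier Transform with Fan-Out Two}

We begin with the conservation law, summed against a potential $\psi$.

\begin{claim}\label{cl:flow}
Suppose a circuit computes $S$. For all $x\in\F^n$, $y\in\F^m$ and real functions $\psi$ on the nodes,
\[
\sum_{e=(a,g)}(\psi(a)-\psi(g))\,t_e\,(y^*u_g)(v_ax)
=\sum_{j=1}^n\psi(j)\,(y^*Se_j)\,x_j-\sum_{l=1}^m\psi(o_l)\,\overline{y_l}\,(Sx)_l .
\]
\end{claim}
\begin{proof}
Put $h(a)=\psi(a)(y^*u_a)(v_ax)$. By the second recurrence in \eqref{eq:rec}, the terms containing $\psi(a)$ add up to $\sum_{\text{nodes }a}h(a)-\sum_l\psi(o_l)\overline{y_l}(Sx)_l$. By the first, the terms containing $\psi(g)$ add up to $-\sum_{\text{gates }g}h(g)$. The gates cancel, and $u_j=Se_j$ at the inputs.
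\end{proof}

\begin{theorem}
Let $F$ be an $n\times n$ unitary matrix with entries of modulus $n^{-1/2}$, where $n\ge10$. If a circuit with at most two wires out of each node computes $F$, then $\sum_e\kappa_e\gtrsim n\log n$.
\end{theorem}
\begin{proof}
Measure distances in the undirected graph of the circuit, and let $R=\lfloor\log_5(n/2)\rfloor$. Degrees are at most $4$, so at least $n/2$ outputs lie farther than $R$ from any given input $i$. Apply Claim~\ref{cl:flow} with $x=e_i$, $y=Fe_i$ and $\psi=\min(R,\dist(i,\cdot))$. The first sum on the right is zero, so
\[
\frac R2\le\sum_l\psi(o_l)|F_{li}|^2\le\sum_{e=(a,g)}|t_e|\,|(F^*u_g)_i|\,|(v_a)_i| .
\]
Summing over $i$ and applying Cauchy--Schwarz on each wire gives $nR/2\le\sum_e\kappa_e$.
\end{proof}

\section{Stable Circuits}

A sketch may have very few outputs, and its circuit may have large fan-out and some very sensitive wires. The next lemma handles all three. Its hypothesis is an averaged form of the RIP.

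\begin{definition}
A matrix $W$ with $n$ columns is \emph{$k$-incoherent} if $\norm{W_T}\le2$ whenever $|T|\le k$, and
\[
\sum_{i=1}^n\sum_{j\in T_i}|(W^*W-I)_{ij}|^2\le\frac n{16}
\]
for all sets $T_1,\dots,T_n$ with $i\in T_i$ and $|T_i|\le k$.
\end{definition}

Every $(k,1/4)$-RIP matrix is $k$-incoherent, since each inner sum is at most $1/16$.

\begin{lemma}\label{lem:main}
Suppose a circuit of size $s$ computes $S\in\F^{m\times n}$. Let $P$ be an orthogonal projection of rank at least $n/4$ with $SP=0$. Let $Q$ be an orthogonal projection such that $QS$ is $k$-incoherent, where $k\ge4$. Then
\[
s\,(\Lambda+n)\gtrsim(n\log k)^2,\qquad\text{where}\quad
\Lambda=\sum_{e=(a,g)}|t_e|^2\,\norm{Qu_g}^2\,\norm{v_aP}^2 .
\]
\end{lemma}

The proof is in Section~\ref{sec:lemma}. We first derive the lower bounds from it.

\begin{theorem}\label{thm:stable}
Let $S\in\F^{m\times n}$ be $(k,1/4)$-RIP, with $m\le n/2$ and $k\ge1$. Every $K$-stable circuit for $S$ has size
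\[
s\gtrsim\frac nK\log(2k).
\]
More generally, this holds if $QS_J$ is $(k,1/4)$-RIP for an orthogonal projection $Q$ and a set $J\subseteq[n]$ with $m+n/4\le3|J|/4$.
\end{theorem}
\begin{proof}
We prove the general form, in which $|J|\ge n/3$. The columns in $J$ are nonzero, so each input in $J$ is an output or the tail of a wire. Hence $2s\ge|J|-m\ge n/4$, which settles the case $k<4$.

For $k\ge4$, turn the inputs outside $J$ into gates with no incoming wire. The new circuit computes $S_J$ and has size at most $s+n\le9s$. No sensitivity has increased. Let $P$ project onto the space of $x\in\F^J$ such that $S_Jx=0$, and $v_ax=0$ for the tail $a$ of every wire with $\kappa_e>K$. Its rank is at least $|J|-m-n/4\ge|J|/4$. The sensitive wires contribute nothing to $\Lambda$, so $\Lambda\le2sK^2$. Lemma~\ref{lem:main} and $n\le8s$ give $s^2K^2\gtrsim(n\log k)^2$.
\end{proof}

\noindent{\bf Many columns.} If $S$ satisfies the hypothesis, then so does $S\otimes I_d$. Thus a $K$-stable circuit for the map $A\mapsto SA$ on $n\times d$ matrices has size $\Omega(nd\log(2k)/K)$, even if it shares work between the columns.

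\begin{corollary}\label{cor:jl}
Let $S\in\R^{m\times n}$ be $(\eps,\delta)$-JL with $m\le n/2$, $\eps\le1/20$ and $\delta\le(9n)^{-4}$. Put $m_0=\eps^{-2}\log(1/\delta)$. With probability at least $1-\sqrt\delta$, the matrix $S$ is $(k,1/10)$-RIP for an integer $k\gtrsim\sqrt{m_0/\log n}$. In that event every $K$-stable circuit for $S$ has size
\[
s\gtrsim\frac nK\log\frac{m_0}{\log n}.
\]
\end{corollary}
\begin{proof}
We use the net argument of \cite{bddw08}. Let $r=\lfloor\log(1/\delta)/(4\log(9n))\rfloor\ge1$. Take a $1/4$-net of the unit sphere of each coordinate subspace of dimension $\min(2r,n)$. These nets need at most $(9n)^{2r}\le\delta^{-1/2}$ points in total. With probability at least $1-\sqrt\delta$ all these points are preserved, and then $S$ is $(2r,2\eps)$-RIP.

Let $h=\lfloor1/(20\eps)\rfloor$ and $k=hr$. For $|T|\le k$, split $S_T^\top S_T-I$ into $h\times h$ blocks of side at most $r$. Each block has norm at most $2\eps$, so the whole matrix has norm at most $2h\eps\le1/10$. Finally, $k\gtrsim\log(1/\delta)/(\eps\log n)\ge\sqrt{m_0/\log n}$. Apply Theorem~\ref{thm:stable}.
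\end{proof}

Call $M\in\F^{n\times n}$ \emph{flat} if $\norm{M-F}\le1/100$ for a unitary $F$ whose entries have modulus at most $2/\sqrt n$. The normalized Fourier, Hadamard and cosine transforms are flat.

\begin{corollary}\label{cor:fft}
Let $M$ be flat, with $n$ sufficiently large. Every circuit for $M$ with size $s$ and noise gain $\rho^2$ satisfies $s\rho^2\gtrsim n\log^2n$. If the circuit is $K$-stable, then $s\gtrsim(n\log n)/K$.
\end{corollary}
\begin{proof}
The rows of $M$ are distinct and are not coordinate vectors, so $s\ge n$. Adding $n$ inputs and $n$ gates gives a circuit for $S=[M,\,-I]\in\F^{n\times2n}$. The old wires keep their sensitivities, and the $2n$ new wires have sensitivity at most $1.01$.

Let $k=\lfloor\sqrt n/20\rfloor$. We have $\norm{M^*M-I}\le0.03$. A $k_1\times k_2$ submatrix of $M$ with $k_1+k_2\le k$ has norm at most $0.01+2\sqrt{k_1k_2/n}\le0.06$. So $S$ is $(k,1/10)$-RIP, and Theorem~\ref{thm:stable} gives the second assertion. For the first, apply Lemma~\ref{lem:main} with $Q=I$ and with $P$ the projection onto $\ker S$. Here $\Lambda\le n\rho^2+3n\le4n\rho^2$.
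\end{proof}

\section{Proof of Lemma~\ref{lem:main}}\label{sec:lemma}

\begin{proof}
Write $W=QS$ and $G=W^*W$. The proof has three parts. We replace the circuit by a graph of degree three, bound the total capacity of its edges from above, and then bound it from below.

\medskip\noindent(I) Consider a node $a$ with $\Delta_a\ge1$ outgoing wires, and fix an order on them. For $j=0,\dots,\lceil\log_2\Delta_a\rceil$, partition these wires into consecutive \emph{blocks} of size $2^j$, where the last block may be shorter. There are $\lceil\Delta_a/2^j\rceil\le2\Delta_a/2^j$ blocks at level $j$.

Replace the wires by a tree with one edge for each block of each level. The edge of the top block starts at $a$. The edge of a block at level $j\ge1$ ends at a new vertex, where the edges of its one or two sub-blocks start. The edge of a level-zero block $\{e\}$ ends at the head of $e$. Doing this at every node gives a graph $\mathcal G$ of maximum degree three.

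For a block $b$ of the node $a$, put
\[
u_b=\sum_{e=(a,g)\in b}t_eu_g,\qquad c_b=\norm{Qu_b}\,\norm{v_aP}.
\]
We call $c_b$ the capacity of the edge $b$.

\medskip\noindent(II) We show that the orders can be chosen so that
\begin{equation}\label{eq:upper}
\sum_bc_b\le5\sqrt{2s\,(3\Lambda+4n)} .
\end{equation}
Fix $a$. For each outgoing wire $e=(a,g)$ let $w_e=\norm{v_aP}\,t_eQu_g$, so that $c_b=\norm{\sum_{e\in b}w_e}$. Put
\[
\Lambda_a=\sum_e\norm{w_e}^2+\Big\|\sum_ew_e\Big\|^2 .
\]
Choose the order uniformly at random, and let $\pi_j$ be the probability that two given wires share a block at level $j$. Expanding the squares gives
\[
\E\sum_{b\text{ at level }j}c_b^2=(1-\pi_j)\sum_e\norm{w_e}^2+\pi_j\Big\|\sum_ew_e\Big\|^2\le\Lambda_a .
\]
By Cauchy--Schwarz, the expected total capacity of the tree is at most $\sum_j\sqrt{2\Delta_a\Lambda_a/2^j}\le5\sqrt{\Delta_a\Lambda_a}$. Fix an order that achieves this bound.

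Next we bound $\sum_a\Lambda_a$. The first terms add up to $\Lambda$. If $a$ is an output, then $v_aP=0$ and the second term vanishes. Otherwise the second term equals $\norm{Qu_a}^2\norm{v_aP}^2$, by \eqref{eq:rec}. For an input this is at most $\norm{We_a}^2\le4$. For a gate it is at most twice the contribution of its incoming wires to $\Lambda$, again by \eqref{eq:rec}. So $\sum_a\Lambda_a\le3\Lambda+4n$. Since $\sum_a\Delta_a\le2s$, Cauchy--Schwarz gives \eqref{eq:upper}.

\medskip\noindent(III) Let $R=\lfloor\log_4k\rfloor\ge1$. A ball of radius $R$ in the undirected graph $\mathcal G$ has at most $4^R\le k$ vertices. For each input $i$, let $T_i$ be the set of inputs within distance $R$ of $i$, and let
\[
\psi_i=\max(0,\,R-\dist(i,\cdot)).
\]
Let $\nabla_b\psi_i$ be the value of $\psi_i$ at the start of the edge $b$ minus its value at the end. For a wire $e=(a,g)$ we have $\psi_i(a)-\psi_i(g)=\sum_{b\ni e}\nabla_b\psi_i$.

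Apply Claim~\ref{cl:flow} with $x=Pe_i$, $y=We_i$ and $\psi=\psi_i$. Here $Sx=0$, $y=Qy$ and $y^*Se_j=G_{ij}$. Writing $a(b)$ for the node that owns the block $b$, we get
\begin{equation}\label{eq:key}
\sum_{j\in T_i}\psi_i(j)\,G_{ij}P_{ji}=\sum_b\nabla_b\psi_i\cdot(W^*Qu_b)_i\cdot(v_{a(b)}P)_i .
\end{equation}
We sum this identity over $i$.

On the left, write $G=I+(G-I)$. The identity matrix contributes $R\tr P$. By Cauchy--Schwarz and incoherence, the rest has modulus at most $R\sqrt{n/16}\,\norm P_F$. Since $\norm P_F^2=\tr P\ge n/4$, the left side has modulus at least
\[
R\sqrt{\tr P}\,\big(\sqrt{\tr P}-\sqrt n/4\big)\ge Rn/8 .
\]

On the right, fix $b$. We have $|\nabla_b\psi_i|\le1$. Moreover $\nabla_b\psi_i=0$ unless $i$ lies in the set $T$ of inputs within distance $R$ of the start of $b$, and $|T|\le k$. So the edge $b$ contributes at most
\[
\norm{W_T^*Qu_b}\,\norm{v_{a(b)}P}\le2c_b .
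\]
Hence $\sum_bc_b\ge Rn/16$. Together with \eqref{eq:upper}, this proves the lemma.
\end{proof}

\section{Lower bound for bounded coefficients}

We now drop stability and assume that $|t_e|\le B$ on every wire, where $B\ge1$. We use the determinant method in the following form, which is essentially the geometric rigidity bound of Raz \cite{raz03}.

\begin{claim}\label{cl:det}
Consider a sequence that consists of the standard basis of $\F^p$ followed by $L$ more vectors. Suppose each of these is a combination of two earlier vectors, with coefficients of modulus at most $B$. Then for every integer $q\ge1$, all the vectors lie within distance $(3B)^{L/q}$ of some subspace of dimension at most $q$.
\end{claim}
\begin{proof}
Let $\Gamma$ be the sum of $ww^*$ over the vectors seen so far. After the basis vectors, $\Gamma=I$. Every vector already seen has $\norm{\Gamma^{-1/2}w}\le1$. So the next vector has $\norm{\Gamma^{-1/2}w}\le2B$, and adding it multiplies $\det\Gamma$ by at most $1+4B^2$. At the end, $\det\Gamma\le(3B)^{2L}$.

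Pick $q$ vectors greedily, each as far as possible from the span of those already picked. Let $\tau$ be the largest distance of any vector from the final span, and assume $\tau>0$. Each greedy distance is at least $\tau$, so the Gram determinant of the picked vectors is at least $\tau^{2q}$. This determinant is at most the product of the $q$ largest eigenvalues of $\Gamma$. That product is at most $\det\Gamma$, because $\Gamma\succeq I$.
\end{proof}

\begin{theorem}\label{thm:bounded}
Let $S\in\F^{m\times n}$ be $(k,1/10)$-RIP with $m\le n/2$ and $k\ge4$. Suppose the $q\ge1$ largest eigenvalues of $S^*S$ add up to at most $n/50$. Then every circuit for $S$ with coefficients of modulus at most $B$ has size
\[
s\gtrsim\frac{q\log\log k}{\log(3B)} .
\]
\end{theorem}
\begin{proof}
Every input is an output or the tail of a wire, so $s\ge n/4$ and $m\le2s$. Also $q\le n/4$, because $\tr S^*S\ge0.9n$.

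Apply Claim~\ref{cl:det} to the vectors $v_a$, with $L=s$. Let $P$ project onto the vectors in $\ker S$ that are annihilated by the resulting space of row vectors. Then $P$ has rank at least $n/2-q\ge n/4$, and $\norm{v_aP}\le(3B)^{s/q}$ for all $a$.

The second recurrence in \eqref{eq:rec} has at most $m+2s\le4s$ terms in total. Adding them one at a time, in reverse topological order, generates all the $u_a$ from the standard basis of $\F^m$. Apply Claim~\ref{cl:det} again, and let $Q$ project onto the orthogonal complement of the resulting subspace. Then $\norm{Qu_a}\le(3B)^{4s/q}$ for all $a$.

We check that $W=QS$ is $k$-incoherent. For $|T|\le k$ we have $\norm{W_T}\le\norm{S_T}\le1.05$. Also
\[
W^*W-I=(S^*S-I)-S^*(I-Q)S .
\]
So the $i$th column of $W^*W-I$, restricted to $T_i$, has norm at most $0.1+1.05\norm{(I-Q)Se_i}$. Since $I-Q$ has rank at most $q$, the hypothesis gives $\norm{(I-Q)S}_F^2\le n/50$. Therefore the double sum in the definition of incoherence is at most
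\[
\big(0.1\sqrt n+1.05\sqrt{n/50}\big)^2\le n/16 .
\]

Put $K=(3B)^{6s/q}$. As $s\ge q$, each wire contributes at most $K^2$ to $\Lambda$. Lemma~\ref{lem:main} gives $(s/n)K\gtrsim\log k$. Since $s/n\le s/q\le(3B)^{s/q}$, we conclude that
\[
(3B)^{7s/q}\gtrsim\log k .
\]
Taking logarithms proves the theorem when $k$ exceeds an absolute constant. For smaller $k$ it follows from $s\ge q$.
\end{proof}

\begin{corollary}\label{cor:bounded}
Consider circuits with coefficients of modulus at most $B$, and let $n$ be sufficiently large.
\begin{enumerate}
\item[(a)] Every flat $n\times n$ matrix needs size $s\gtrsim n\log\log n/\log(3B)$.
\item[(b)] With probability $1-O(\sqrt\delta)$, a matrix $S$ as in Corollary~\ref{cor:jl} needs size
\[
s\gtrsim\frac{\min(n,m_0)\,\log\log(m_0/\log n)}{\log(3B)} .
\]
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), take $S=[M,\,-I]$ and $k$ as in the proof of Corollary~\ref{cor:fft}. Its circuit has size at most $2s$. Since $\norm S^2\le3$, Theorem~\ref{thm:bounded} applies with $q=\lfloor n/75\rfloor$.

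For (b), Corollary~\ref{cor:jl} supplies the RIP. Claim~\ref{cl:spectrum} in Appendix~\ref{app:spectrum} supplies the eigenvalue condition with $q=\lfloor c\min(n,m_0)\rfloor$. If $q=0$ or $k<4$, the bound follows from $s\ge n/4$.
\end{proof}

\section{Lower bound for the $\ell_\infty$ guarantee}

\begin{definition}
A random matrix $S\in\R^{m\times n}$ has the \emph{$\ell_\infty$ guarantee} with parameters $(d,\eps,\delta)$ if the following holds for every $A\in\R^{n\times d}$ of rank $d$ and every $b\in\R^n$. With probability at least $1-\delta$, inequality \eqref{eq:linf} holds and $\norm{SAx}^2=(1\pm0.1)\norm{Ax}^2$ for all $x$.
\end{definition}

\begin{theorem}\label{thm:linf}
Let $S$ have the $\ell_\infty$ guarantee, with $d\le m\le n/8$ and $\eps\le1$. With probability at least $1/2$, every $K$-stable circuit for $S$ has size
\[
s\gtrsim\frac nK\log\frac{d^2}{1+\eps^2n}\quad\text{if }\delta\le\frac1{100},
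\qquad\qquad
s\gtrsim\frac nK\log\frac d{\eps^2}\quad\text{if }\delta\le n^{-3}.
\]
\end{theorem}
\begin{proof}
We first reduce to finding many good columns, and then find them in each case.

\medskip\noindent(I) Write $S_j$ for the $j$th column of $S$. For a set $T\subseteq[n]$ of size $d$, let $A$ consist of the coordinate vectors in $T$, and put $H=S_T^\dagger S$. We index the rows of $H$ by $T$. If $b$ is supported outside $T$, then $x^*=0$ and $x'=Hb$, so \eqref{eq:linf} reads
\begin{equation}\label{eq:H}
\norm{Hb}_\infty\le\eps\norm b/\sqrt d .
\end{equation}
Call $T$ \emph{embedded} if $\norm{S_T^\top S_T-I}\le0.1$.

Let $T_0$ have size $d-1$, and let $Q$ project onto the orthogonal complement of the columns of $S_{T_0}$. If $i\notin T_0$ and $T=T_0\cup\{i\}$ is embedded, then
\[
0.9\le\norm{QS_i}^2\le\norm{S_i}^2\le1.1,\qquad H_{ij}=\frac{\langle QS_i,QS_j\rangle}{\norm{QS_i}^2}.
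\]
Given $\mu>0$, call $i\notin T_0$ \emph{good} for $T_0$ if $T$ is embedded and $|H_{ij}|\le\mu$ for all $j\notin T$ with $\norm{S_j}^2\le1.1$.

Let $J$ be the set of good indices. The Gram matrix of $QS_J$ has diagonal entries $1\pm0.1$, and its other entries have modulus at most $1.1\mu$. So $QS_J$ is $(k,1/4)$-RIP for $k=\max(1,\lfloor1/(10\mu)\rfloor)$. If $|J|\ge3n/4$, Theorem~\ref{thm:stable} gives $s\gtrsim(n/K)\log(1/\mu)$.

\medskip\noindent(II) Suppose $\delta\le n^{-3}$. Take $\mu=\eps/\sqrt d$ and any $T_0$. Apply the guarantee to $T=T_0\cup\{i\}$ and $b=e_j$, for all distinct $i,j\notin T_0$. With probability at least $1-1/n$, every $i\notin T_0$ is good. This proves the second bound.

\medskip\noindent(III) Suppose $\delta\le1/100$. Put
\[
\lambda=\sqrt{1+\eps^2n},\qquad\mu^2=400\lambda/d,\qquad p=1/(2\lambda).
\]
Choose $T$ uniformly at random. Let the entries of $b$ outside $T$ be independent, equal to $0$ with probability $1-p$ and to a random sign otherwise. Call $j\notin T$ \emph{heavy} if $\norm{He_j}_\infty>\mu$. Call the pair $(S,T)$ \emph{bad} if $T$ is not embedded or there are at least $1/p$ heavy indices.

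We claim that for a bad pair, the guarantee fails with probability at least $1/5$ over $b$. This is clear if $T$ is not embedded. Otherwise, the support of $b$ contains a heavy index with probability at least $1-1/e$. Given the other entries, at least one of the two signs at that index makes $\norm{Hb}_\infty>\mu$. Also $\norm b^2\le10pn$ with probability at least $0.9$, and then $\eps^2\norm b^2/d\le5\lambda/d<\mu^2$. So \eqref{eq:H} fails with probability at least $(1-1/e)/2-0.1>1/5$. It follows that $(S,T)$ is bad with probability at most $5\delta\le0.05$.

Now suppose $(S,T)$ is not bad. If $\norm{S_j}^2\le1.1$, then $\norm{He_j}^2\le1.1/0.9<2$. So at most $2/\mu^2$ entries of $He_j$ exceed $\mu$ in modulus. Hence all but $2/(p\mu^2)=d/100$ indices $i\in T$ are good for $T\setminus\{i\}$.

A random $T$ with a random element $i$ is the same as a random $T_0$ with a random $i\notin T_0$. So $i$ fails to be good for $T_0$ with probability at most $0.06$. By Markov's inequality, with probability at least $1/2$ over $S$, some $T_0$ has at least $0.88(n-d+1)\ge3n/4$ good indices. Part (I) now gives the first bound, since Theorem~\ref{thm:stable} also gives $s\gtrsim n/K$.
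\end{proof}

\newpage
\newpage
\appendix
\section*{Appendix}

\section{The standard sketches are stable}

Write the FFT as $\log_2n$ layers of unitary butterflies. Then all $u_a$ and $v_a$ are unit vectors, and every wire has sensitivity $1/\sqrt2$.

For Count-Sketch with $z$ nonzeros per column, add up each row along a balanced tree. A wire that carries $j$ terms has sensitivity $\sqrt{j/z}$. There are $nz$ terms in total, so only $O(n/K^2)$ wires carry more than $K^2z$ of them. The circuit is therefore $O(1)$-stable.

\begin{claim}
Let $S$ be an SRHT matrix with $m\ge2$ independently sampled rows. With probability at least $0.9$, it has a $30$-stable circuit of size $O(n\log m)$.
\end{claim}
\begin{proof}
Multiply the inputs by $\pm\sqrt{n/m}$. These wires have sensitivity $1$. Then apply the $\log_2n$ layers of orthogonal butterflies, and delete every gate with no path to an output, as in \cite{al09}.

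A gate $g$ in layer $j$ reaches $n/2^j$ nodes of the last layer, each with coefficient $\pm\sqrt{2^j/n}$. The number $N_g$ of samples among these nodes is binomial with mean $\lambda_j=m/2^j$. The gate survives with probability at most $\min(1,\lambda_j)$, so the expected size is $O(n\log m)$.

For a wire $e=(a,g)$ we have $\norm{v_a}^2=n/m$ and $\norm{u_g}^2=N_g2^j/n$. Hence $\kappa_e^2=N_g/(2\lambda_j)$. Using $\Pr[N_g\ge1]\le\lambda_j$ and Chebyshev's inequality,
\[
\Pr[\kappa_e>K]\le\min\big(\lambda_j,\,1/(K^4\lambda_j)\big).
\]
The sum of these bounds over $j$ is at most $4/K^2$. So the expected number of wires with $\kappa_e>K$ is at most $8n/K^2$. Take $K=30$ and apply Markov's inequality to this number and to the size.
\end{proof}

\section{The spectrum of a JL matrix}\label{app:spectrum}

Estimates of a similar kind on the singular values of JL matrices appear in \cite{fhl23}.

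\begin{claim}\label{cl:spectrum}
There is an absolute constant $c>0$ with the following property. Let $S$ be $(\eps,\delta)$-JL with $\eps\le1$, and let $q=\lfloor c\min(n,\eps^{-2}\log(1/\delta))\rfloor$. With probability $1-O(\sqrt\delta)$, the $q$ largest eigenvalues of $S^\top S$ add up to at most $n/50$.
\end{claim}
\begin{proof}
Fix an $S$ for which the sum exceeds $n/50$, and let $\Pi$ project onto the span of the $q$ top eigenvectors. Say that $x$ \emph{fails} if $|\norm{Sx}^2-\norm x^2|>\eps\norm x^2$. Let $x\sim N(0,I)$, let $\theta=10^5\eps$, and put $\tilde x=x+(\sqrt{1+\theta}-1)\Pi x$. If neither $x$ nor $\tilde x$ fails, then
\begin{equation}\label{eq:tilt}
\theta\norm{S\Pi x}^2=\norm{S\tilde x}^2-\norm{Sx}^2\le2\eps\norm x^2+2\theta\norm{\Pi x}^2 .
\end{equation}
The variable $Z=\norm{S\Pi x}^2$ has $\E Z>n/50$ and $\E Z^2\le3(\E Z)^2$. By the Paley--Zygmund inequality, $Z\ge n/100$ with probability at least $1/12$. Also $\norm x^2\le100n$ and $\norm{\Pi x}^2\le100q$, each with probability at least $0.99$. For small $c$, these three events contradict \eqref{eq:tilt}. So one of $x,\tilde x$ fails with probability at least $1/40$.

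The relative entropy of the law of $\tilde x$ with respect to that of $x$ is $\frac q2(\theta-\log(1+\theta))\le q\theta^2/4$. By the data processing inequality,
\[
\Pr[\tilde x\text{ fails}]\cdot\log\frac1{\Pr[x\text{ fails}]}\le q\theta^2/4+\log2 .
\]
In either case $x$ fails with probability at least $2^{-40}e^{-10q\theta^2}$, which is at least $2^{-40}\sqrt\delta$ for small $c$. The average of this probability over $S$ is at most $\delta$. So such matrices $S$ have probability at most $2^{40}\sqrt\delta$.
\end{proof}

\section{Unstable circuits do not obey the lower bound}

\begin{theorem}\label{thm:example}
For every $\mu\in(0,1)$ there are arbitrarily large $n$ and matrices $S\in\R^{m\times n}$ with the following properties. We have $m=O(\mu^{-4}\log n)$ and $m\le n/8$. Every entry of $S^\top S-I$ has modulus at most $\mu$. A circuit with at most $3n$ gates and coefficients in $[-1,1]$ computes $S$.

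Moreover, for infinitely many $n$ there is a $(13\mu,(9n)^{-4})$-JL distribution with at most $n/8$ rows whose matrices have such circuits.
\end{theorem}

For $\mu=1/(10k)$ the matrix $S$ is $(k,1/10)$-RIP. So Theorem~\ref{thm:stable} needs stability, and $q$ cannot be replaced by $n$ in Theorem~\ref{thm:bounded}.

\begin{proof}
(I) We define the matrix. Let $D$ be a sufficiently large integer, and choose $\gamma$ with $(1-\mu)^{\gamma-1}\le\mu/2$. Take a connected $D$-regular graph $(V,E)$ of girth at least $\gamma$ \cite{es63}, and fix a vertex $r$. For an edge set $a\in\mathbb Z_2^E$, let $\partial a\in\mathbb Z_2^V$ be its set of vertices of odd degree. Let $X$ be the set of $a$ such that $\partial a=\{r\}+\{w\}$ for some vertex $w=w(a)$. Put $N=|X|$, and note that $N\ge|V|>D$.

The columns are indexed by the unordered pairs $\{a,a+e\}$, where $a\in X$ and the edge $e$ is incident to $w(a)$. Then $a+e\in X$, and $w(a+e)$ is the other end of $e$. Each element of $X$ lies in $D$ pairs, so $n=DN/2\le N^2$. We name each pair so that $a_e=0$.

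Let $\xi\in\{0,1\}^E$ have independent entries of mean $\mu/2$. Put $\chi_a=(-1)^{\langle a,\xi\rangle}$ and
\[
y_{a,e}=\frac{\chi_a-\chi_{a+e}}{\sqrt{2\mu}}=\sqrt{2/\mu}\;\chi_a\,\xi_e .
\]
Then $\E y_{a,e}^2=1$, and $|\E y_{a,e}y_{a',e'}|\le\mu/2$ for $e\ne e'$. Suppose $e=e'$ and $a\ne a'$. Then $\partial(a+a')$ is $0$ or $\partial e$, so $a+a'$ or $a+a'+e$ contains a cycle. Hence $|a+a'|\ge\gamma-1$, and
\[
\E y_{a,e}y_{a',e}=(1-\mu)^{|a+a'|}\le\mu/2 .
\]
Let the rows of $S$ be $m$ independent copies of $y/\sqrt m$. Products of two entries of $y$ have modulus at most $2/\mu$. By Hoeffding's inequality, for $m=O(\mu^{-4}\log n)$ there is an outcome in which every entry of $S^\top S$ is within $\mu/2$ of its mean. For large $D$ we have $m\le n/8$.

\medskip\noindent(II) We build the circuit. We have $S=(2\mu m)^{-1/2}YC$, where $C$ is the $N\times n$ signed incidence matrix of the pairs and $Y$ is the $m\times N$ matrix of sampled signs $\chi_a$. Applying $C$ takes at most $DN=2n$ gates.

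We apply $Y$ by the mailman algorithm \cite{lz09}. Split its rows into groups of $h=\lfloor\log_2N\rfloor$. For each group, add up the coordinates whose columns have the same sign pattern. Then multiply by the $h\times2^h$ matrix of all patterns. This takes $O(2^h)$ gates: compute one row, merge the patterns that differ only in that row, and recurse. So $Y$ costs $O(N\lceil m/h\rceil)=O(\mu^{-4}n/D)$ gates, which is at most $n/2$ for large $D$. The final scaling costs $m$ gates. The total is at most $3n$.

\medskip\noindent(III) We obtain the JL distribution. Fix one matrix $S_0$ as above, with $n_0$ columns, and let $n$ be a large multiple of $n_0$. Multiply the coordinates by random signs $\sigma_i$, permute them at random, and apply $S_0$ to each block of $n_0$ coordinates. The signs and the permutation need no extra gates.

Fix a unit vector $x$. The error in its squared norm is $\sum_{i,j}Z_{ij}\sigma_i\sigma_jx_ix_j$, where $|Z_{ij}|\le\mu$, and $Z_{ij}=0$ unless $i$ and $j$ share a block. The diagonal contributes at most $\mu$.

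Call $i$ large if $x_i^2\ge n^{-1/2}$. There are at most $\sqrt n$ large indices. Some block contains $12$ of them with probability at most $n\,2^{n_0}n^{-6}$. Otherwise, the pairs of distinct large indices contribute at most $11\mu$.

Given the permutation, the remaining terms form a polynomial of degree two in the signs, with mean zero and variance $O(n_0n^{-1/2})$. Its $L_{24}$ norm is at most $23$ times its $L_2$ norm, by hypercontractivity \cite[Theorem 9.21]{od14}. So it exceeds $\mu$ in modulus with probability $O_{\mu,n_0}(n^{-6})$. For large $n$, the total error is at most $13\mu$ except with probability $(9n)^{-4}$.
\end{proof}

\end{document}
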